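\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{defi}{Definition}[subsection]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{rem}[defi]{Remark}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\coh}{\mathrm{H}}
\newcommand{\hur}{\mathrm{Hur}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wh}{\widehat}

\title{The Hurewicz Map of Projective Varieties and Hodge Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

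\begin{document}
\maketitle

\begin{abstract}
We study the Hurewicz map of smooth complex projective varieties with infinite fundamental group. We construct a surface for which the image of $\pi_2\otimes\Q\to\coh_2$ is not a sub-Hodge structure (Thm.\ref{thmsurface}). Equivalently, the second cohomology of its fundamental group is not a sub-Hodge structure of its own second cohomology. We give examples in every degree $n\geq 3$ as well, all having one cocompact lattice of $\PU(2,1)$ as fundamental group (Thm.\ref{thmhigher}). So Morgan's mixed Hodge structures on homotopy groups have no extension to general varieties which is compatible with the Hurewicz map. The method is to regard a spherical class as a class with local coefficients and to detect it by a twisted differential form.
\end{abstract}

\begin{center}
\textit{Keywords: Hurewicz map, Hodge structure, K\"ahler group,\\
local system, ball quotient.}
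\end{center}

\section{Introduction}

In \cite{morgan}, Morgan used Sullivan's de Rham homotopy theory \cite{sul} to put mixed Hodge structures on the rational homotopy groups of simply connected smooth complex varieties (see also \cite{hain}). The Hurewicz map is a morphism for these structures. So if $X$ is projective and simply connected, the subspace
\[
\hur_n(X):=\operatorname{Im}\bigl(\pi_n(X)\otimes\Q\to\coh_n(X;\Q)\bigr)
\]
is a sub-Hodge structure. This subspace is defined whatever the fundamental group is, and the following question arises.

\begin{question}
Let $X$ be a smooth complex projective variety and $n\geq 2$. Is $\hur_n(X)$ a sub-Hodge structure of $\coh_n(X;\Q)$?
\end{question}

By Hopf's theorem, $\coh^2(\pi_1(X);\Q)$ is the annihilator of $\hur_2(X)$ in $\coh^2(X;\Q)$. So the case $n=2$ asks whether the second cohomology of a projective group inherits a Hodge structure, as the first cohomology does. The question is taken up by Katzarkov, Pantev and To\"en \cite{kpt}, who, as far as we know, had it from Eyssidieux. They obtain a positive answer when $\pi_1(X)$ is algebraically good and $\pi_i(X)$ is finitely generated for $1<i<n$. In this paper, we show that the answer is negative for every $n\geq 2$.

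Our method bears some resemblance to Moriya's de Rham homotopy theory of non-nilpotent spaces \cite{moriya}, whose idea is to read homotopy classes from differential forms with local coefficients. The main coefficient system is a regular representation of the fundamental group, handled as a limit of local systems of finite rank. In \cite[subsection 4.1]{moriya}, such forms recover the first homotopy group of infinite rank up to a completion. We study one spherical class $\tau$, using three versions of the regular representation of a lattice $\Gamma$.
\begin{enumerate}
\item Every spherical class lifts to homology with coefficients in $\Q[\Gamma]$. We compute enough of this homology to see that $\tau$ is orthogonal to all spherical classes.
\item We find a holomorphic $2$-form with coefficients in $\ell^2\Gamma$ whose period on $\tau$ is not zero.
\item We deduce that $\tau$ survives with coefficients in a finite rank system $\Q[\Gamma/\Gamma_j]$, that is, on a finite cover.
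\end{enumerate}
The first and third facts cannot both hold if the spherical classes form a polarized sub-Hodge structure.

\subsubsection{Main results}

\begin{thm}[Thm.\ref{thmsurface}]\label{result1}
There exist a smooth complex projective surface $X$ and a non-zero primitive class $\tau\in\hur_2(X)$ whose intersection number with every element of $\hur_2(X)$ is zero. Neither $\hur_2(X)\subset\coh_2(X;\Q)$ nor $\coh^2(\pi_1(X);\Q)\subset\coh^2(X;\Q)$ is a sub-Hodge structure.
\end{thm}

In higher degrees the fundamental group can be taken to be linear.

\begin{thm}[Thm.\ref{thmhigher}]\label{result2}
There exists a torsion-free cocompact lattice $\Gamma\subset\PU(2,1)$ with the following property. For each $n\geq 3$ there is a smooth complex projective variety $X_n$ of dimension $n$ such that $\pi_1(X_n)\cong\Gamma$ and $\hur_n(X_n)$ is not a sub-Hodge structure.
\end{thm}

The image of a morphism of mixed Hodge structures is a sub-Hodge structure, so we obtain the following.

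\begin{cor}
For each $n\geq 2$ there is a smooth complex projective variety $X$ such that $\pi_n(X)\otimes\Q$ cannot be made into a filtered union of mixed Hodge structures for which the Hurewicz map is a morphism.
\end{cor}

\subsubsection{The example}

Take the four lines $z_1=\pm a$, $z_2=\pm a$ in the unit ball of $\C^2$, and their translates by a deep congruence lattice. Their image in a suitable ball quotient is a nodal curve, and $X$ is the resolution of a double cover branched along it. The square bounded by the four lines gives a spherical class $\tau$ of self-intersection zero. Away from bounded clusters of at most four lines, the translates are arranged like a forest. For this reason no sphere has a non-zero intersection number with $\tau$.

\subsubsection{Relation with other works}

The closest works are \cite{kpt} and Pridham's \cite{prid}. They put Hodge structures on the schematic homotopy types of \cite{champs} and on relative Malcev homotopy types, and pass to the actual homotopy groups under goodness and finiteness assumptions. Our theorems show that such assumptions cannot be removed. In particular, by the result of \cite{kpt} quoted above, the fundamental group of our surface is not algebraically good. We know of no earlier counterexample to the question in any degree.

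Several ingredients are borrowed. Branched covers along totally geodesic submanifolds which lie far apart go back to Gromov and Thurston \cite{gt}. For ball quotients, the covers exist by a theorem of Stover and Toledo \cite{st}. The congruence argument in subsection \ref{arithmetic} is of a standard kind, see \cite{millson}. Totally geodesic divisors and reducible curves were used to produce unusual projective groups by Toledo \cite{toledo} and by Bogomolov and Katzarkov \cite{bk}. The use of blow-ups to carry a Hodge theoretic phenomenon into a higher degree is familiar from \cite{voisin}. The proofs do not depend on the theorems of \cite{moriya} or \cite{kpt}.

\subsubsection{Organization of the paper}

In section \ref{preliminaries}, we give a criterion in terms of local coefficients and state three known theorems. In section \ref{arrangements}, we study sparse arrangements of lines in the ball and the twisted homology of their complements. In section \ref{degreetwo}, we construct the surface and prove Thm.\ref{result1}. In section \ref{higher}, we prove Thm.\ref{result2}.

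\subsection{Notations and terminologies}

Homology and cohomology have coefficients in $\Q$ unless others are indicated. For a smooth projective variety, $C$ denotes the Weil operator, which is $i^{p-q}$ on $\coh^{p,q}$ and acts on real homology by duality. A sub-Hodge structure, tensored with $\R$, is stable under $C$. Pullbacks, pushforwards, Gysin maps, Poincar\'e duality and the K\"unneth isomorphism are compatible with $C$.

$\B\subset\C^2$ is the open unit ball and $\overline{\B}$ is its closure. Its complex hyperbolic metric is normalized by $d(0,z)=\operatorname{artanh}|z|$, and $B(x,r)$ is the open metric ball. The group $\aut(\B)=\PU(2,1)$ acts on $\overline{\B}$ by projective transformations. A \emph{line} is a non-empty intersection of $\B$ with a complex affine line. Lines are totally geodesic, and $\aut(\B)$ permutes them.

\section{Preliminaries}\label{preliminaries}

\subsection{Spherical classes and local coefficients}

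Let $\Gamma\subset\PU(2,1)$ be a torsion-free cocompact lattice. Then $S=\Gamma\backslash\B$ is a smooth projective surface. For a smooth projective variety $Z$ with a morphism to $S$, put $\wh Z=Z\times_S\B$ and let $p:\wh Z\to Z$ be the covering map. Then $\coh_*(\wh Z)=\coh_*(Z;\Q[\Gamma])$.

\begin{defi}\label{defpair}
Let $n\geq 2$. An \textup{obstructing pair of degree} $n$ on $Z$ is a pair of classes $\tau\in\hur_n(Z)$ and $\xi\in\coh^n(Z)$ such that $p^*\xi=0$ and $\xi(C\tau)\neq 0$.
\end{defi}

\begin{lem}\label{lempair}
If $Z$ has an obstructing pair of degree $n$, then $\hur_n(Z)$ is not a sub-Hodge structure.
\end{lem}

\begin{proof}
Every map $S^n\to Z$ lifts to $\wh Z$, so $\xi$ vanishes on $\hur_n(Z)\otimes\R$. Hence this subspace contains $\tau$ but not $C\tau$.
\end{proof}

\subsection{Three known theorems}

An arithmetic lattice of $\PU(2,1)$ is of \emph{simple type} if it is defined by a Hermitian form in three variables over a CM field. The following is the cohomological statement on which Stover and Toledo base their construction of branched covers. It relies on the work of Bergeron, Millson and Moeglin \cite{bmm}.

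\begin{thm}[\cite{st}]\label{thmst}
Let $\Gamma\subset\PU(2,1)$ be a torsion-free cocompact congruence arithmetic lattice of simple type. Let $Y$ be a divisor on $\Gamma\backslash\B$ whose components are totally geodesic. Then on some finite \'etale cover the pullback of the rational class $[Y]$ is a linear combination of cup products of classes of degree one.
\end{thm}

\begin{cor}\label{corst}
Under the same assumptions, the pullback of $\cO(Y)$ to some finite \'etale cover is the square of a line bundle.
\end{cor}

\begin{proof}
After passing to a cover, we have $m[Y]=\sum_i\alpha_i\cup\beta_i$ in integral cohomology, where $m\geq 1$ and $\alpha_i,\beta_i$ have degree one. On a further finite cover every $\alpha_i$ is divisible by $2m$. There $[Y]-2\eta$ is a torsion class for some integral class $\eta$. A torsion class of degree two is the Bockstein of a character of finite order, so it vanishes on one more cover. Now $[Y]=2\eta$. Thus $\eta$ has type $(1,1)$ and is the Chern class of a line bundle. The claim follows as $\mathrm{Pic}^0$ is divisible.
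\end{proof}

The next theorem is the special case of \cite[Thm.4.4.4]{hormander} for a bounded domain.

\begin{thm}[\cite{hormander}]\label{thmhormander}
Let $\varphi$ be a plurisubharmonic function on $\B$ such that $e^{-\varphi}$ is locally integrable. For each $x\in\B$ there is a holomorphic function $g$ on $\B$ with $g(x)=1$ and $\int_\B|g|^2e^{-\varphi}<\infty$, the integral being taken for the Lebesgue measure.
\end{thm}

\begin{thm}[\cite{luck}]\label{thmluck}
Let $\Gamma\supset\Gamma_1\supset\Gamma_2\supset\cdots$ be normal subgroups of finite index with trivial intersection. Let $M$ be a finite matrix over $\Z[\Gamma]$ and $M_j$ its reduction to $\Q[\Gamma/\Gamma_j]$. Then $\operatorname{rank}_\Q(M_j)/[\Gamma:\Gamma_j]$ converges to the von Neumann dimension of the closure of the image of $M$ acting on $\ell^2$-vectors.
\end{thm}

\section{Sparse arrangements of lines}\label{arrangements}

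\subsection{Sparse arrangements}

Put $a=2^{-5/4}$, so that $0<a<1/2$. Let $\cC$ be the set of the four lines
\[
z_1=a,\qquad z_1=-a,\qquad z_2=a,\qquad z_2=-a.
\]
We also put
\[
P=\{|z_1|<3/5,\ |z_2|<3/5\},\qquad T=\{|z_1|=|z_2|=1/2\}.
\]
Then $T\subset P$, $\overline P\subset\B$, and the four crossing points of $\cC$ lie in $P$. The closures of two different lines of $\cC$ have no common point on $\partial\B$. We fix $r_0$ such that $\overline P\subset B(0,r_0)$.

\begin{defi}\label{defsparse}
Let $R>r_0$. A set $\cL$ of lines containing $\cC$ is \textup{$R$-sparse} if for each $x\in\B$ there is $g\in\aut(\B)$ such that all lines of $\cL$ meeting $B(x,R)$ belong to $g\cC$.
\end{defi}

Such a set is locally finite, and the only singularities of the union $\bigcup\cL$ are nodes. The only lines of $\cL$ which meet $B(0,R)$ are those of $\cC$. A subset of $\cL$ containing $\cC$ is again $R$-sparse.

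By a \emph{half-space} we mean the image of $H_0=\{z\in\overline{\B}\mid\re z_1>0\}$ under an element of $\aut(\B)$. We say a line lies \emph{deep} in a half-space $H$ if its closure in $\overline{\B}$ is contained in $H$. The following lemma allows us to take a finite sparse arrangement apart.

\begin{lem}\label{lemcap}
There exists $R_0>r_0$ with the following property. For every finite $R_0$-sparse set $\cL\neq\cC$, there is a half-space $H$ such that
\begin{enumerate}
\item $H$ is disjoint from $B(0,r_0)$,
\item some line of $\cL$ lies deep in $H$, and
\item at most one line of $\cL$ meets $H$ without lying deep in $H$.
\end{enumerate}
\end{lem}

\begin{proof}
For $t\in\R$, let $H_t$ be the image of $H_0$ under the automorphism
\[
z\longmapsto\Bigl(\frac{z_1+s}{1+sz_1},\ \frac{\sqrt{1-s^2}\,z_2}{1+sz_1}\Bigr),\qquad s=\tanh t.
\]
These sets are open in $\overline{\B}$. They grow as $t$ decreases, and their union is $\overline{\B}\setminus\{(-1,0)\}$. The line $\ell_0=\{z_1=0\}$ lies deep in $H_t$ for $t<0$. Let
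\[
\mathfrak h=\{z\in\B\mid |1+z_1|^2\leq 1-|z|^2\}.
\]
This horoball contains the closed metric ball of radius $d$ about $(-\tanh d,0)$ for every $d>0$. Its closure meets $\partial\B$ only at $(-1,0)$.

\emph{Step 1. For each $t$ there is $\rho_t$ such that every line meeting both $\mathfrak h$ and $H_t$ meets $B(0,\rho_t)$.}

Otherwise some sequence of such lines leaves every compact subset of $\B$. Their Euclidean diameters tend to zero. So a subsequence converges to a point of $\partial\B$ lying in the closures of both $\mathfrak h$ and $H_t$. This is impossible, since $(-1,0)$ is not in the closure of $H_t$.

\emph{Step 2. There is $t_0\leq-1$ with the following property. Whenever $\ell_0\in g\cC$, there is $t\in\{-1,t_0\}$ such that at most one line of $g\cC$ meets both $\mathfrak h$ and $H_t$ without lying deep in $H_t$.}

Let $Q$ be the set of those $g$ with $\ell_0\in g\cC$ for which another line of $g\cC$ meets $B(0,\rho_{-1})$. For $g\notin Q$ we can take $t=-1$ by Step 1. For $g\in Q$, the point $g^{-1}(0)$ lies on one line of $\cC$ and within distance $\rho_{-1}$ of another. Such points form a bounded set, because the two lines have no common point at infinity. Hence $\overline Q$ is compact.

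For each $g\in\overline Q$, at most one line of $g\cC$ has $(-1,0)$ in its closure. So at least three lines of $g\cC$ lie deep in $H_t$ for some $t$. This is an open condition on $g$, and it persists when $t$ decreases. By compactness a single value $t_0\leq -1$ serves for all $g\in\overline Q$.

\emph{Step 3.} Choose $R_0>\max(\rho_{t_0},\,r_0+|t_0|)$. Let $\cL$ be as in the statement. Let $\ell\in\cL$ be a line at the largest distance $d$ from the origin $o$. Since $\cL\neq\cC$, we have $d\geq R_0$.

We change coordinates by an automorphism which takes the point of $\ell$ nearest to $o$ to $0$, and takes $o$ to $(-\tanh d,0)$. Then $\ell=\ell_0$, and every line of $\cL$ meets $\mathfrak h$. By Step 1 and sparseness, the lines of $\cL$ which meet $H_{t_0}$ belong to one set $g\cC$, and this set contains $\ell_0$. Take $t$ as in Step 2 and put $H=H_t\subset H_{t_0}$. The second and third conditions hold.

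The projection $z\mapsto z_1$ to the hyperbolic disc does not increase distances. So the distance from $o$ to $H\cap\B$ is at least $d-|t|>r_0$. This is the first condition.
\end{proof}

We fix this $R_0$ for the rest of the paper.

\subsection{Twisted homology of the complement}

Let $\cL$ be $R_0$-sparse and put $U_\cL=\B\setminus\bigcup\cL$. Choose a holomorphic function $F$ on $\B$ whose divisor is $\bigcup\cL$. Let $\chi$ be the rank one $\Q$-local system on $U_\cL$ given by the sign of the double cover $w^2=F$. Its monodromy around each line is $-1$.

A nowhere zero holomorphic function on a convex open set $\Omega\subset\B$ has a square root. So the restriction of $\chi$ to $\Omega\cap U_\cL$ depends, up to isomorphism, only on the lines which meet $\Omega$.

Taking $\Omega=P$, we see that $\chi$ is trivial on $T$, since $z_j^2-a^2$ has a square root on the circle $|z_j|=1/2$. After we choose an orientation and a trivialization, intersection with $T$ defines a linear map
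\[
I_\cL:\coh_2(U_\cL;\chi)\longrightarrow\Q.
\]

\begin{prop}\label{propvanish}
$I_\cL=0$ for every $R_0$-sparse set $\cL$.
\end{prop}

\begin{proof}
A given cycle lies in some ball $B(0,r)$ with $r>r_0$, and only finitely many lines meet this ball. Its intersection number with $T$ does not change if we discard the other lines. So we may assume $\cL$ is finite, and we use induction on its cardinality.

Let $\cL=\cC$. The tori $T_s=\{|z_1|=|z_2|=s\}$ for $1/2\leq s<1/\sqrt2$ give an isotopy of $T$ inside $U_\cC$. They leave every compact subset of $\B$ as $s\to1/\sqrt2$. Hence $I_\cC=0$.

Let $\cL\neq\cC$. Take $H$ as in Lem.\ref{lemcap}, and choose coordinates in which $H=H_0$. Let $\cL'$ be obtained from $\cL$ by removing the lines which lie deep in $H$. Then $\cC\subset\cL'\subsetneq\cL$. Choose $\epsilon>0$ such that the removed lines lie in $\{\re z_1>\epsilon\}$, and put
\[
U_+=U_\cL\cap\{\re z_1>0\},\qquad U_-=U_\cL\cap\{\re z_1<\epsilon\}.
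\]
The set $U_+\cap U_-$ is a convex open set with at most one line removed. It is either contractible, or homotopy equivalent to a circle on which $\chi$ has monodromy $-1$. In both cases $\coh_1(U_+\cap U_-;\chi)=0$. By the Mayer--Vietoris sequence, every class in $\coh_2(U_\cL;\chi)$ is a sum $y_++y_-$, where $y_\pm$ comes from $U_\pm$.

The torus $T$ lies in $U_-$ and is disjoint from $U_+$, so $I_\cL(y_+)=0$. We also have $U_-=U_{\cL'}\cap\{\re z_1<\epsilon\}$, and the two local systems agree on this set. So $I_\cL(y_-)$ is a multiple of $I_{\cL'}(y_-)$, which is zero by induction.
\end{proof}

\subsection{Arithmetic arrangements}\label{arithmetic}

Let $K=\Q(\sqrt2,i)\subset\C$, with ring of integers $\cO_K$. Consider the Hermitian form
\[
h(x,y)=x_1\bar y_1+x_2\bar y_2-\sqrt2\,x_0\bar y_0
\]
on $K^3$. It has signature $(2,1)$ at the given place. It is definite at the other archimedean place, so it is anisotropic over $K$. We identify the set of negative complex directions with $\B$ by $z_j=2^{-1/4}x_j/x_0$.

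For $N\geq 3$, let $\Gamma(N)$ be the principal congruence subgroup of level $N$ in $\mathrm{SU}(h,\cO_K)$. It is a torsion-free cocompact arithmetic lattice of simple type. The lines of $\cC$ are the orthogonal complements of the vectors
\[
v_1,v_2=(\pm1,\,2\sqrt2,\,0),\qquad v_3,v_4=(\pm1,\,0,\,2\sqrt2),
\]
written in the order $(x_0,x_1,x_2)$.

\begin{lem}\label{lemarith}
For large $N$, the set $\Gamma(N)\cC$ is $R_0$-sparse.
\end{lem}

\begin{proof}
Let $w\in\Gamma(N)v_i$ and $w'\in\Gamma(N)v_j$ be vectors whose lines meet one ball $B(x,R_0)$. Put
\[
\beta=h(w,w')-h(v_i,v_j)\in N\cO_K.
\]
The vectors of $\C^3$ with a fixed positive norm whose lines meet $B(0,R_0)$ form a bounded set. Moving $x$ to $0$, we see that $|\beta|$ is bounded by a constant independent of $N$ and $x$. At the other place, $\beta$ is bounded by the Cauchy--Schwarz inequality. So $\beta=0$ when $N$ is large.

If $i=j$, this gives $h(w-w',w-w')=0$, and hence $w=w'$. Thus the lines meeting $B(x,R_0)$ are given by vectors $w_i$, with $i$ in a subset of $\{1,2,3,4\}$, such that $h(w_i,w_j)=h(v_i,v_j)$. As $h$ is anisotropic, $v_i\mapsto w_i$ defines an isometry between the $K$-linear spans. By Witt's theorem it extends to an isometry of $K^3$. This gives the required element of $\aut(\B)$.
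\end{proof}

\section{The Hurewicz map in degree two}\label{degreetwo}

\subsection{The double cover}

Fix $N$ as in Lem.\ref{lemarith} and put $\cL=\Gamma(N)\cC$. The image of $\bigcup\cL$ in $\Gamma(N)\backslash\B$ is a compact nodal curve with totally geodesic components. By Cor.\ref{corst}, there is a subgroup $\Gamma\subset\Gamma(N)$ of finite index such that the preimage $Y$ of this curve in $S=\Gamma\backslash\B$ satisfies $\cO(Y)\cong L^{2}$ for a line bundle $L$.

The bundle $L$ defines a double cover of $S$ branched along $Y$, with an ordinary double point over each node. Let $X$ be its minimal resolution and $\iota$ the covering involution. Equivalently, $X$ is a double cover of the blow-up $S'$ of $S$ at the nodes, branched along the strict transform of $Y$. It is a smooth projective surface.

The pullback of $L$ to $\B$ is trivial. So $\wh X$ is the minimal resolution of
\[
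\{(z,w)\in\B\times\C\mid w^2=F(z)\},
\]
where $F$ has divisor $\bigcup\cL$. It does not change when we replace $\Gamma$ by a subgroup of finite index and $X$ by the corresponding cover. On $P$ we have
\begin{equation}\label{eqlocal}
F=u^2\,(z_1^2-a^2)(z_2^2-a^2)
\end{equation}
with $u$ holomorphic and nowhere zero.

The preimage of $T$ in $\wh X$ consists of two tori $T^+$ and $T^-$, which we orient from $T$. Put
\[
\wh\tau=[T^+]-[T^-]\in\coh_2(\wh X;\Z).
\]
Clearly $\iota_*\wh\tau=-\wh\tau$.

\begin{lem}\label{lemspherical}
The class $\wh\tau$ is represented by a map $S^2\to\wh X$.
\end{lem}

\begin{proof}
By the Hurewicz theorem, it is enough to show that the preimage of $P$ in $\wh X$ is simply connected. Let $A=\{(z,w)\mid w^2=z^2-a^2,\ |z|<3/5\}$, with the involution $w\mapsto-w$. By (\ref{eqlocal}), the singular double cover of $P$ is the quotient of $A\times A$ by the diagonal involution.

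The annulus $A$ has an equivariant deformation retraction onto the circle lying over $[-a,a]$, on which the involution is a reflection. So the quotient is homotopy equivalent to $(S^1\times S^1)/\pm1\cong S^2$. Resolving ordinary double points does not change the fundamental group.
\end{proof}

\begin{lem}\label{lemorth}
The intersection number $\wh\tau\cdot y$ is zero for every $y\in\coh_2(\wh X)$.
\end{lem}

\begin{proof}
The involution $\iota$ preserves intersection numbers, so we may assume $\iota_*y=-y$. Let $\wh X^\circ$ be the preimage of $U_\cL$ and let $\Sigma$ be the complementary curve. By duality,
\[
\coh_2(\wh X,\wh X^\circ)\cong\coh^2_c(\Sigma),
\]
and this space has a basis indexed by the irreducible components of $\Sigma$. These are the ramification curves and the exceptional curves, and $\iota$ maps each of them holomorphically to itself. So $\iota$ acts trivially on this space.

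Hence $y$ comes from the anti-invariant part of $\coh_2(\wh X^\circ)$, which is $\coh_2(U_\cL;\chi)$. On this part, intersection with $\wh\tau$ is a multiple of $I_\cL$. The claim follows from Prop.\ref{propvanish}.
\end{proof}

\subsection{Detection by a twisted form}

A square integrable form on $\wh X$ is the same as a square integrable form on $X$ with coefficients in $\ell^2\Gamma$. We first find such a form which detects $\wh\tau$.

\begin{lem}\label{lemform}
There is a holomorphic $2$-form $\omega$ on $\wh X$ such that $\int_{\wh X}\omega\wedge\bar\omega<\infty$ and $\int_{\wh\tau}\omega\neq0$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the space of holomorphic functions $g$ on $\B$ with $\int_\B|g|^2/|F|<\infty$. It is a module over the polynomial ring $\C[z_1,z_2]$. For $g\in\mathcal A$, put
\[
\omega_g=\frac{g\,dz_1\wedge dz_2}{w}.
\]
This form is holomorphic and square integrable on $\wh X^\circ$, so it extends holomorphically to $\wh X$.

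Since $\bigcup\cL$ has normal crossings, $1/|F|$ is locally integrable. We apply Thm.\ref{thmhormander} to $\varphi=\log|F|$. By compactness, there are $g_1,\dots,g_m\in\mathcal A$ with no common zero on $\overline P$. As $P$ is Stein, we can write $u=\sum_kb_kg_k$ with $b_k$ holomorphic on $P$. Replacing each $b_k$ by a Taylor polynomial, we find elements $g\in\mathcal A$ which are arbitrarily close to $u$ on $T$. For $g=u$, the formula (\ref{eqlocal}) gives
\[
\int_{\wh\tau}\frac{u\,dz_1\wedge dz_2}{w}
=\pm2\Bigl(\oint_{|z|=1/2}\frac{dz}{\sqrt{z^2-a^2}}\Bigr)^2=\pm2(2\pi i)^2\neq0 .
\]
So $\omega=\omega_g$ has a non-zero period for a suitable $g\in\mathcal A$.
\end{proof}

We now pass to local systems of finite rank. The group $\Gamma$ is residually finite, so we can choose subgroups $\Gamma_j$ as in Thm.\ref{thmluck}.

\begin{prop}\label{propsurvive}
For large $j$, the image of $\wh\tau$ in
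\[
\coh_2(X;\Q[\Gamma/\Gamma_j])=\coh_2(\Gamma_j\backslash\wh X)
\]
is not zero.
\end{prop}

\begin{proof}
Take a smooth triangulation of $X$ and lift it to $\wh X$. The simplicial chains $\Lambda_*$ of $\wh X$ form a complex of finitely generated free $\Z[\Gamma]$-modules. Let $c\in\Lambda_2$ be a cycle representing $\wh\tau$. We compare the two maps
\[
\partial:\Lambda_3\to\Lambda_2,\qquad
\partial':\Lambda_3\oplus\Z[\Gamma]\to\Lambda_2,\quad\partial'(x,\lambda)=\partial x+\lambda c .
\]

Let $\omega$ be as in Lem.\ref{lemform}. It is closed, so integration of $\omega$ is a simplicial cocycle. By the mean value inequality, $|\int_\sigma\omega|^2$ is bounded by a constant times the integral of $\omega\wedge\bar\omega$ over a neighborhood of the simplex $\sigma$. We choose these neighborhoods $\Gamma$-equivariantly and relatively compact. Then the constant is uniform and the neighborhoods have bounded overlap. So the cocycle is square summable.

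It is therefore a continuous functional on the $\ell^2$-chains. It vanishes on the closure of the image of $\partial$, but not on $c$. So the closure of the image of $\partial'$ is strictly larger than that of $\partial$, and it has a strictly larger von Neumann dimension. By Thm.\ref{thmluck}, $\operatorname{rank}\partial'_j>\operatorname{rank}\partial_j$ for large $j$. If the image of $c$ were a rational boundary in $\Gamma_j\backslash\wh X$, then all its translates would be boundaries, and the two ranks would be equal.
\end{proof}

\subsection{The surface}

We replace $\Gamma$ by such a subgroup $\Gamma_j$, and $S$, $S'$ and $X$ by the corresponding covers. Then $\tau:=p_*\wh\tau\in\coh_2(X)$ is not zero. Let $\xi\in\coh^2(X)$ be its Poincar\'e dual.

\begin{thm}\label{thmsurface}
\textup{(1)} The class $\tau$ lies in $\hur_2(X)$ and is orthogonal to $\hur_2(X)$. Some ample class vanishes on $\tau$.\\
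\textup{(2)} $(\tau,\xi)$ is an obstructing pair of degree $2$.\\
\textup{(3)} Neither $\hur_2(X)$ nor $\coh^2(\pi_1(X))\subset\coh^2(X)$ is a sub-Hodge structure.
\end{thm}

\begin{proof}
By Lem.\ref{lemspherical}, $\tau\in\hur_2(X)$. For $y\in\coh_2(\wh X)$, Lem.\ref{lemorth} gives
\[
\xi(p_*y)=\tau\cdot p_*y=\sum_{\gamma\in\Gamma}\wh\tau\cdot\gamma_*y=0 .
\]
So $p^*\xi=0$. As spheres lift to $\wh X$, the class $\tau$ is orthogonal to $\hur_2(X)$. The sum of an ample class and its pullback by $\iota$ is an invariant ample class. It vanishes on $\tau$ because $\iota_*\tau=-\tau$. This proves (1).

Thus $\xi$ is a non-zero real primitive class. Write $\xi=\xi'+\xi''$, where $\xi'$ has type $(2,0)+(0,2)$ and $\xi''$ has type $(1,1)$. Then $C\xi=-\xi'+\xi''$. By the Hodge--Riemann relations,
\[
\xi(C\tau)=-\int_X\xi'\cup\xi'+\int_X\xi''\cup\xi''<0 .
\]
This proves (2).

By Lem.\ref{lempair}, $\hur_2(X)$ is not a sub-Hodge structure. So its annihilator $\coh^2(\pi_1(X))$ is not one either.
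\end{proof}

\begin{rem}
The class $\xi$ lies in $\coh^2(\pi_1(X))$, and every element of this subspace vanishes on $\tau$. So the intersection form of $X$ is degenerate on $\coh^2(\pi_1(X))$. We do not know whether there is an example in degree two whose fundamental group is linear.
\end{rem}

\section{The Hurewicz map in higher degrees}\label{higher}

We keep the notation $\Gamma$, $S$, $S'$, $X$, $\tau$ and $\xi$ of Thm.\ref{thmsurface}.

\subsection{Degree three}

Let $E$ be an elliptic curve. The fixed locus of $\iota\times(-1)$ on $X\times E$ is a smooth curve. Let $\beta:V\to X\times E$ be the blow-up along this curve, and let $\varpi:V\to X_3$ be the quotient by the lifted involution. The fixed locus on $V$ is a divisor, so $X_3$ is a smooth projective threefold. It maps to $S'$, and hence to $S$.

\begin{prop}\label{propthree}
$\pi_1(X_3)\cong\Gamma$, and $X_3$ has an obstructing pair of degree $3$.
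\end{prop}

\begin{proof}
We first show that $\wh X_3$ is simply connected. It maps to $\wh S'$, which is a blow-up of $\B$ at a discrete set and so is simply connected. This map has a section, given by the strict transform of $\wh X\times\{0\}$. Away from the branch curve it is a bundle with fiber $E$.

The fundamental group of this bundle surjects onto $\pi_1(\wh X_3)$. It is generated by loops in the section and loops in one fiber. Loops in the section are contractible in $\wh X_3$. Over a small polydisc centered on the branch curve, $\wh X_3$ is the product of a disc $\Delta$ with the minimal resolution of $(\Delta\times E)/\pm1$. This is simply connected, because $(\Delta\times E)/\pm1$ is homotopy equivalent to $E/\pm1\cong S^2$. So loops in a fiber are contractible as well.

Thus $\pi_1(X_3)\cong\Gamma$. By the Hurewicz theorem, $\pi_3(\wh X_3)\to\coh_3(\wh X_3;\Z)$ is surjective.

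Choose $e\in\coh_1(E)$ and $e^*\in\coh^1(E)$ with $e^*(Ce)\neq0$. Both $\xi$ and $e^*$ are anti-invariant, so there is $\xi_3\in\coh^3(X_3)$ with $\varpi^*\xi_3=\beta^*(\xi\times e^*)$. The pullback of $\xi_3$ to $\wh V$ is zero, since $p^*\xi=0$. As $\coh^3(\wh X_3)\to\coh^3(\wh V)$ is injective, we get $p^*\xi_3=0$.

The class $\wh\tau\times e$ is supported on $(T^+\cup T^-)\times E$, away from the center of the blow-up. So it lifts to $\coh_3(\wh V)$. Let $\theta\in\coh_3(V)$ be the image of this lift, and put $\tau_3=\varpi_*\theta$. Then $\tau_3$ comes from $\coh_3(\wh X_3)$, so it lies in $\hur_3(X_3)$. Finally, $\beta_*\theta=\tau\times e$ gives
\[
\xi_3(C\tau_3)=(\xi\times e^*)\bigl(C(\tau\times e)\bigr)=\pm\,\xi(C\tau)\,e^*(Ce)\neq0 .\qedhere
\]
\end{proof}

\subsection{Raising the degree}

\begin{lem}\label{lemblowup}
Let $Z$ be a smooth projective variety over $S$ with an obstructing pair $(\tau_Z,\xi_Z)$ of degree $n$. If $n=2$, assume that some ample class vanishes on $\tau_Z$. Then there is a smooth projective variety $Z'$ over $S$, of dimension at least $n+2$, which has $\pi_1(Z')\cong\Gamma$ and an obstructing pair of degree $n+2$.
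\end{lem}

\begin{proof}
Embed $Z$ in $\PP^m$. If $n=2$, we use a multiple of the given ample class. We take $m$ so large that $m\geq n$ and the resulting embedding of $Z$ in $W=S\times\PP^m$ has codimension at least $n+2$. Let $Z'$ be the blow-up of $W$ along $Z$. Then $\pi_1(Z')\cong\Gamma$.

Let $j:D\to Z'$ be the exceptional divisor and $\pi:D\to Z$ its projection. Put
\[
q=\pi_*j^!:\coh_{n+2}(Z')\longrightarrow\coh_n(Z),\qquad \xi'=\xi_Z\circ q=j_*\pi^*\xi_Z .
\]
The map $q$ commutes with $C$. Gysin maps commute with pullback to coverings, so $p^*\xi'=0$. It remains to find $\tau'\in\hur_{n+2}(Z')$ such that $q(\tau')$ is a non-zero multiple of $\tau_Z$.

Let $\sigma:S^n\to Z$ be a smooth map representing a non-zero multiple of $\tau_Z$. It is null-homotopic in $W$. Indeed, $S$ is aspherical, so $\pi_n(W)=\pi_n(\PP^m)$. This group is zero for $n\geq 3$, and for $n=2$ the map $\sigma$ has degree zero in $\PP^m$ by our assumption.

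As the codimension is large, the pullback by $\sigma$ of the normal bundle has two sections $\nu,\nu'$ which are everywhere linearly independent over $\C$. They define a map
\[
\Phi:S^n\times\PP^1\longrightarrow D,\qquad\Phi(x,[s:t])=[\,s\nu(x)+t\nu'(x)\,].
\]
The restriction of $\Phi$ to $S^n\times\{[1:0]\}$ is homotopic in $Z'$ to the map obtained by pushing $\sigma$ off $Z$ along $\nu$. The latter is null-homotopic in $W$, and hence in $W\setminus Z$ by general position. So $j\circ\Phi$ factors up to homotopy through
\[
(S^n\times\PP^1)/(S^n\times\{[1:0]\})\simeq S^2\vee S^{n+2}.
\]
Therefore $\tau'=j_*\Phi_*[S^n\times\PP^1]$ lies in $\hur_{n+2}(Z')$. The normal bundle of $D$ has degree $-1$ on the lines in the fibers of $\pi$. So $q(\tau')=-\sigma_*[S^n]$, as required.
\end{proof}

\begin{thm}\label{thmhigher}
For each $n\geq 3$ there is a smooth projective variety $X_n$ of dimension $n$ such that $\pi_1(X_n)\cong\Gamma$ and $\hur_n(X_n)$ is not a sub-Hodge structure.
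\end{thm}

\begin{proof}
For $n=3$ this follows from Prop.\ref{propthree} and Lem.\ref{lempair}. Let $n\geq 4$. We apply Lem.\ref{lemblowup} repeatedly, starting from Thm.\ref{thmsurface} if $n$ is even and from Prop.\ref{propthree} if $n$ is odd. We obtain a variety $Z$ of dimension at least $n$ with $\pi_1(Z)\cong\Gamma$. By Lem.\ref{lempair}, $\hur_n(Z)$ is not a sub-Hodge structure.

Let $X_n\subset Z$ be a smooth $n$-dimensional intersection of general hyperplane sections. By the Lefschetz theorem, $\pi_1(X_n)\cong\Gamma$ and $\pi_n(X_n)\to\pi_n(Z)$ is surjective. So the morphism of Hodge structures $\coh_n(X_n)\to\coh_n(Z)$ maps $\hur_n(X_n)$ onto $\hur_n(Z)$. Hence $\hur_n(X_n)$ is not a sub-Hodge structure.
\end{proof}

\end{document}
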